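\documentclass{elsart}
\usepackage{amsmath}
\usepackage{amsfonts}
\usepackage{amssymb}

\newcommand{\Km}{\mathit{Km}}
\newcommand{\KA}{\mathit{KA}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\eps}{\varepsilon}
\newcommand{\defin}[1]{\emph{\textbf{#1}}}

\newtheorem{lemma}{Lemma}[subsection]
\newtheorem{proposition}{Proposition}[subsection]
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{corollary}{Corollary}[subsection]
\newtheorem{definition}{Definition}[subsection]

\newenvironment{proof}{\noindent\textbf{proof: }}{\hspace{\stretch{1}} $\square$}

\begin{document}
\begin{frontmatter}
\title{Algorithmic probability and monotone complexity:\\ a polylogarithmic gap}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In this paper we study how badly the coding theorem fails on continuous
spaces. We show that the monotone complexity of a binary word of length at
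most $n$ can exceed the negative logarithm of its algorithmic probability by
$(\log n)^{1/5-o(1)}$. The best previous lower bound, due to Day, has order
$\log\log n$. The proof rests on a theorem about online packing of nested
intervals, obtained by a randomized construction. The gap carries over to
every computable metric space without isolated points.
\end{abstract}
\end{frontmatter}

\section{Introduction}

Algorithmic information theory measures an object in two ways: by the length
of its shortest description, and by the probability that a random description
produces it. For finite objects the coding theorem says that the two agree up
to an additive constant. For infinite objects, which are observed through
finite approximations, the corresponding quantities are the monotone
complexity $\Km$ and the a priori complexity $\KA$, both introduced in the
early 1970s (\cite{ZL70}, \cite{Lev73}; see also \cite{Sch73}).

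For a \emph{computable} measure, probabilities can always be turned into
descriptions of the right length. This is what underlies the characterization
of Martin-L\"of randomness by monotone complexity. Hoyrup and Rojas
(\cite{HR09}), continuing work of G\'acs (\cite{Gac05}), showed that every
computable probability space has a binary representation, through which
characterizations of randomness by complexity pass from the Cantor space to
metric spaces. The output distribution of an arbitrary probabilistic algorithm,
however, is only \emph{lower semi-computable}. How much is lost when such a
distribution is turned into descriptions?

Levin (\cite{Lev73}) conjectured that nothing is lost, that is,
$\Km=\KA+O(1)$. G\'acs (\cite{Gac83}) refuted this. For binary words his lower
bound on the difference grows like an inverse of Ackermann's function. Day
(\cite{Day11}) improved it: for every $c<1$ there are infinitely many $x$ with
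$$
\Km(x)-\KA(x)>c\log\log|x| .
$$
In the other direction there is the classical bound
$\Km(x)\leq\KA(x)+O(\log|x|)$. Chapter 5 of \cite{SUV17} gives an account of
these results.

We improve Day's bound exponentially, and prove the following:
\begin{itemize}
\item for every large $n$, some word $x$ of length at most $n$ satisfies
$$
\Km(x)-\KA(x)\geq c\,\frac{(\log n)^{1/5}}{(\log\log n)^{2/5}},
$$
where $c>0$ is a constant (theorem \ref{theorem_gap});
\item the same gap occurs among the ideal balls of any computable metric space
without isolated points (corollary \ref{corollary_metric}).
\end{itemize}
In particular the gap is not bounded by any power of $\log\log|x|$. We do not
determine its exact order, and we do not claim that the exponent $1/5$ is
optimal.

Like G\'acs and Day, we work with a game in which a Client requests intervals
for the nodes of a tree and a Server allocates them. The game is due to G\'acs
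and the terminology follows \cite{SUV17}. The earlier strategies count space
that the Server has to keep in reserve. Such space can be reused by smaller
requests, so successive recursive calls must work at different scales, and this
makes the trees very deep. We count only space that has really been allocated.
It can never be recovered, so the gains of successive layers of the tree add
up, and an extremely small gain per layer is enough. We obtain this gain by
making the requests in a random order.

In section \ref{basic} we recall the two complexities and define the game.
Section \ref{schedule} describes the random order. In section \ref{filling} we
prove that, under this order, almost all the intervals that the Server gives to
the nodes of a layer must contain unused space. In section \ref{gap} we derive
the results on complexity.

\section{Basic definitions}\label{basic}

\subsection{Semimeasures and monotone machines}

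The set of binary words is $2^*$. Two words are \emph{comparable} if one is a
prefix of the other. Logarithms are in base $2$ and $\lambda$ is the Lebesgue
measure. A \emph{dyadic interval} is an interval $[i2^{-a},(i+1)2^{-a})$ with
$i,a\in\mathbb{N}$.

\begin{definition}
A \defin{semimeasure} is a function $\mu:2^*\to[0,1]$ such that
$\mu(x)\geq\mu(x0)+\mu(x1)$ for all $x$.

A \defin{monotone machine} is a r.e.\ set $U$ of pairs $(p,x)$ of words such
that, if $(p,x),(q,y)\in U$ and $p,q$ are comparable, then $x,y$ are
comparable. We say that $p$ \defin{produces} $x$ if $U$ pairs a prefix of $p$
with an extension of $x$. The least length of such a $p$ is $\Km_U(x)$.
\end{definition}

We use the following standard facts (see \cite{SUV17}, chapter 5). There is a
lower semi-computable semimeasure $\mathbf{a}$, the \defin{algorithmic
probability}, which dominates every other one up to a constant factor. We put
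$\KA=-\log\mathbf{a}$. There is a monotone machine $U$ such that
$\Km_U\leq\Km_V+O(1)$ for every monotone machine $V$. We fix it and put
$\Km=\Km_U$. Finally, for some monotone machine, a uniformly random infinite
input has a prefix producing $x$ with probability at least $\mathbf{a}(x)$, for
every $x$.

\subsection{The allocation game}

\begin{definition}
Let $n\geq0$ and $A\geq1$ be integers. In the game $\G(n,A)$ the Client makes
\defin{requests} one at a time, never the same one twice, and may stop at any
moment. A request is a pair $(x,y)$ with $|x|\leq n$ and
$y\in\{1,2^{-1},\ldots,2^{-n}\}$. The Server answers it with a dyadic interval
of length $y$ inside $[0,A)$. Intervals given to incomparable words must be
disjoint. If there is no legal answer, the Server is \defin{stuck}.

The \defin{cost} of a position is the maximum of $\sum y$ over all sets of
requests already made whose words are pairwise incomparable. Its \defin{area}
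is the measure of the union of the answers.

We say that \defin{depth $n$ forces $f$} if, for every $A$, the Client has a
strategy in $\G(n,A)$ which keeps the cost at most $1$ and ends either with a
stuck Server or with area at least $f$.
\end{definition}

Depth $0$ forces $1$. Since $A$ is arbitrary, a strategy can be played inside a
larger game \emph{below a word $u$ and at scale $2^{-a}$}: prefix all words by
$u$ and multiply all lengths by $2^{-a}$. Cost and area are then multiplied by
$2^{-a}$. The game is finite and has perfect information, so for any winning
condition one of the players has a winning strategy.

\section{A random schedule}\label{schedule}

\subsection{Definition}

Let $T$ be a large integer. Asymptotic notation refers to $T\to\infty$. Put
$$
R=T^{40T},\qquad L=\lceil 30\,T\ln R\rceil,\qquad d=R^{(L+2)T},\qquad
N=2^{T+1}(L+1)^T,
$$
$$
G=3T,\qquad \tau_g=\tfrac12(8dR)^{1-g}\quad(1\leq g\leq G),\qquad
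\eps=\tau_G/R .
$$
Let $M=2^m$ be the least power of two with $M\geq Rd/\eps$. For large $T$ we
have $L+1\leq T^3$ and $N\leq T^{4T}$. Hence
\begin{equation}\label{sizes}
\log\frac1\eps=O(T^5\log^2T)
\qquad\mbox{and}\qquad
2^{O(T)}\,NL\log\frac1\eps=o(R^{1/4}).
\end{equation}

In this section and the next, a \emph{node} is a word of length at most $d$
over the alphabet $\{0,1\}^m$. Its length $|v|$ is its \emph{depth}, and the
nodes of depth $d$ are the \emph{leaves}. A node is \emph{below} $v$ if it
extends $v$ or equals $v$. The \emph{weight} of $v$ is $\omega(v)=M^{-|v|}$.

We define a randomized procedure which \emph{plays} leaves one after the other,
each at most once. It has three features. The leaves below a node are played in
$2^T$ instalments. Some randomly chosen children of each node are withheld for
a long time. Almost all withheld leaves are played in the end, but the scale at
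which this happens is unpredictable.

A \defin{job} at a node $b$ is a procedure which can play only leaves below
$b$. Whenever the order of several actions is left unspecified, any fixed order
will do.

\begin{definition}\label{pass}
A \defin{pass} is specified by a root $u$, a length $x$, an order
$o\in\{-T,\ldots,T\}$, at most one job at each node of depth $|u|+x$ below $u$,
and a possibly empty set of \defin{inherited marks} on nodes.

A pass of order $-T$ simply runs its jobs. Any other pass first marks each node
below $u$ of depth in $(|u|,|u|+x]$, independently and with probability
$$
\theta=\sqrt R/x .
$$
These are its \defin{own marks}. Own and inherited marks are called
\defin{active}. The pass divides $[|u|,|u|+x)$ into $R$ intervals of length
$\ell=x/R$, and then runs the block rooted at $u$.

There is a \defin{block} for each of these intervals $[a,a+\ell)$ and each node
$u'$ of depth $a$ below $u$. Its root is $u'$. Its job at a node $b$ of depth
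$a+\ell$ below $u'$ is to run the block rooted at $b$; for the last interval it
is instead the job of the pass at $b$, if there is one. This job is
\defin{held at depth $j$} if the path from $u'$ (excluded) to $b$ (included)
carries an active mark, and the first such mark has depth $j+1$. A block is run
as follows.
\begin{itemize}
\item If $o\geq1$, it runs two passes of order $o-1$, with root $u'$ and length
$\ell$, one after the other. The first receives the jobs that are not held and
are located at a node whose last letter has $o$-th bit $0$. It inherits no
marks. The second receives all the other jobs and inherits the active marks.

\item If $o\leq0$, it first runs the jobs that are not held. It then divides
$[a,a+\ell)$ into $R$ equal intervals, divides each of these in the same way,
and so on, $L$ times in all. The resulting intervals are its \defin{windows}.
The $R$ windows obtained by dividing one interval form a \defin{family}. The
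block treats its $R$ largest windows, the deepest first.

To \defin{treat} a window $W=[i,i')$, first treat its $R$ subwindows, if it has
any, the deepest first. Then toss a coin which gives heads with probability
$1/9$. On tails do nothing more. On heads, \defin{hand over} all jobs that are
held at a depth in $W$ and were not handed over earlier. This means that for
each node of depth $i$ below $u'$ we run a pass of order $o-1$ with that root,
length $i'-i$ and no inherited marks. Its job at a node $b'$ of depth $i'$ is
to run the jobs just handed over which are located below $b'$.
\end{itemize}
The \defin{schedule} is the pass of order $T$ and length $d$, rooted at the
empty word and without inherited marks, whose job at a leaf plays that leaf.
\end{definition}

Passes of order $o\geq0$ have length $R^{(L+1)T+o}$. The length of a pass of
order $-r$ is a power of $R$ which is at least $R^{(L+1)(T-r)}$. So all the
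divisions above are exact, and $1/d\leq\theta\leq1$.

\subsection{Elementary properties}

A pass with root $u$ and length $x$ is a \defin{pass at $v$} if $v$ is below
$u$ and $|v|<|u|+x$. If its order is not $-T$, exactly one of its blocks
\emph{contains} $v$, in the sense that $v$ is below the root of the block and
$|v|\in[a,a+\ell)$. The passes at $v$ launched by this block are the
\defin{subpasses at $v$}. Every pass at $v$, other than the schedule itself,
arises in this way. Every played leaf below $v$ is played during some pass of
order $0$ at $v$.

Let $e$ be a pass at $v$ of order greater than $-T$, and let $[a,a+\ell)$ be
the interval of its block containing $v$. The \defin{shadow} of $e$ at $v$ is
the set of leaves below $v$ having an ancestor (possibly the leaf itself) of
depth in $(a,a+\ell]$ which carries an own mark of $e$. The node $v$ is
\defin{shaded} if, for some pass at $v$, the shadow contains more than a
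fraction $R^{-1/4}$ of the leaves below $v$.

\begin{lemma}\label{counts}
There are at most $N$ passes at any node. A node is shaded with probability at
most $NR^{-1/4}$. A leaf is played with probability at least $1-1/R$.
\end{lemma}

\begin{proof}
a pass at $v$ has at most two subpasses at $v$ if its order is positive, and at
most $L$ otherwise. This gives the first claim.

Given the past, a leaf falls in the shadow of a new pass with probability at
most $\theta\ell=R^{-1/2}$. The second claim follows from Markov's inequality
and the first claim.

For the third, follow the jobs which lead to a given leaf. Each block gives the
relevant job to at most one pass, and each pass has $R$ blocks on the path to
the leaf. So at most $2R^{2T}$ blocks of order $\leq0$ are involved. The leaf
is lost only if, in one of them, the relevant job is held at some depth and all
$L$ windows containing that depth get tails. For each block this has
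conditional probability at most $(8/9)^L\leq R^{-3T}$.
\end{proof}

\begin{definition}
Let $e$ be a pass at $v$ of order $o>-T$. If $o\leq0$, the \defin{opening} of
$e$ at $v$ is the part of $e$ which precedes its first subpass at $v$. If
$o\geq1$, it is the part of $e$ which ends with the opening of its second
subpass at $v$. In both cases the opening is the whole of $e$ if there is no
subpass at $v$.
\end{definition}

\begin{lemma}\label{unshaded}
Suppose that $v$ is not shaded, and let $e$ be a pass at $v$ of order $o>-T$.
\begin{enumerate}
\item If a child of $v$ carries an active mark of $e$, no leaf below that child
is played during the opening of $e$.
\item A leaf below $v$ which is played during $e$ is played either during the
opening of $e$ or during a pass at $v$ of order less than $\min(o,0)$.
\item A pass of order $0$ at $v$ plays at most a fraction $2^{1-T}$ of the
leaves below $v$. All the passes of negative order at $v$ together play at most
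a fraction $NR^{-1/4}$ of them.
\end{enumerate}
\end{lemma}

\begin{proof}
consider the block of $e$ containing $v$. There is no active mark on the path
from its root (excluded) to $v$ (included). Indeed, such a mark would be an own
mark of some pass at $v$, whose shadow would contain all the leaves below $v$.
Thus no job below $v$ is held at a depth less than $|v|$, and the jobs below a
marked child of $v$ are held at depth exactly $|v|$.

Let $o\leq0$. A job below $v$ held at depth $|v|$ can be run only by a subpass
at $v$, which gives (1). When the first subpass at $v$ starts, the jobs which
are not held have been run, and all windows lying entirely deeper than $|v|$
have been treated. Windows consisting of depths less than $|v|$ hand over no
job below $v$. This gives (2).

For $o\geq1$ we use induction on $o$. The first subpass at $v$ lies within the
opening and receives no held job. The second inherits the marks. So (1) and (2)
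for the second subpass imply (1) and (2) for $e$.

For (3), fix a pass of order $0$ at $v$, and consider the $T$ passes of
positive order at $v$ from which it descends. A leaf below $v$ which is in none
of their shadows is directed to first or second subpasses according to $T$
distinct bits, all located in letters after $v$. So the pass plays at most a
fraction $2^{-T}+TR^{-1/4}\leq2^{1-T}$ of the leaves below $v$. Finally, a leaf
below $v$ played during a pass of negative order at $v$ belongs to a job held
by a block of order $0$ containing $v$. It therefore lies in the shadow of one
of the at most $N$ passes at $v$.
\end{proof}

\section{Filling nested pages}\label{filling}

\subsection{Fillings}

\begin{definition}
Let $1\leq S\leq2^{T-4}$. A \defin{filling of rate $S$} is a rule which, each
time a leaf is played, \defin{assigns} to it a finite union of half-open
subintervals of $[0,\infty)$. This set has measure at most $SM^{-d}$, is
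disjoint from the sets assigned earlier, and depends only on the sequence of
leaves played so far. Points not yet assigned are \defin{holes}. We write
$h(I)$ for the current proportion of holes in an interval $I$.

When the schedule is over, the rule gives a \defin{page} to some of the nodes
$v$ of depth less than $d$. The page $P_v$ is a dyadic interval of length
$y_{|v|}$, where $y_j=M^{-j}/2$, and all its assigned points must be assigned
to leaves below $v$. The node $v$ is \defin{sealed} if it has a page and
$h(P_v)\leq\eps$ at the end.
\end{definition}

If all nodes had pages, their total length would be $d/2$, whereas the assigned
set has measure at most $S$. To seal most nodes, a filling must therefore nest
a great many pages around a typical point. We show that this cannot be done.

\begin{theorem}\label{theorem_filling}
For every sufficiently large $T$ and every filling,
$$
\E\sum_{v\ \mathrm{sealed}}\lambda(P_v)\leq d/8 .
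$$
\end{theorem}

The proof occupies the rest of this section. We first show that an opening can
reduce the holes of a page only by a limited factor. A sealed page must then
make progress in many passes launched by coins, and we show that few of the
pages around a given point can do so. All estimates are uniform in the filling.

\subsection{Persistence of holes}

A node $v$ is \defin{weak} if it is not shaded, has a page, and for some pass
$e$ at $v$ of order greater than $-T$ the following holds: $h(P_v)$ lies in
$[\eps,3/4]$ at the start of $e$, and has been divided by more than $4d$ at the
end of the opening of $e$. We then say that $e$ \emph{witnesses} the weakness
of $v$.

\begin{lemma}\label{weak}
$\E\sum_{v\ \mathrm{weak}}\lambda(P_v)=o(d)$.
\end{lemma}

\begin{proof}
fix a pass $e$ with root $u$ and length $x$. Condition on the history at its
start, before its own marks are drawn. In this proof $h$ refers to that moment.

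Let $v$ be a node below $u$ with $|v|<|u|+x$. A \emph{candidate for $v$} is a
dyadic interval $P$ of length $y_{|v|}$ such that $\eps\leq h(P)\leq3/4$ and
all its assigned points are assigned to leaves below $v$. A candidate contains
assigned points, so it determines its node. For the same reason, the node of a
candidate contained in $P$ is below the node of $P$. For any node $c$,
\begin{equation}\label{union}
\lambda\Big(\bigcup\{\mbox{candidates for nodes below }c\}\Big)\leq
4S\omega(c),
\end{equation}
because the maximal such candidates are disjoint, and a quarter of each is
assigned to leaves below $c$. In particular the sum of the lengths of all
candidates is at most $4Sx\omega(u)$.

Sort the candidates into classes according to the power of two $\gamma$ with
$\gamma<h(P)\leq2\gamma$. There are $O(\log(1/\eps))$ classes. Fix one of them.
By (\ref{union}), the holes lying in candidates of this class have measure at
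most $8\gamma S\omega(u)$. The \emph{owner} of such a hole is the node of the
smallest candidate of the class which contains it.

Let $P$ be a candidate of the class, for the node $v$, and let
$H=h(P)\lambda(P)$. The owners of its holes are below $v$. Call a hole of $P$
\emph{protected} if its owner is $v$, or is below a child of $v$ carrying an
own mark of $e$. The protected holes have expected measure at least $\theta H$.
By (\ref{union}), the holes owned below any one child have measure at most
$8S\lambda(P)/M$. Hence the variance is at most $8S\theta H\lambda(P)/M$. By
Chebyshev's inequality, the protected holes have measure less than $\theta H/2$
with probability at most
$$
\frac{32S}{M\theta h(P)}\leq\frac{32Sd}{M\eps}\leq\frac{32S}{R}.
$$
Over all classes, the candidates for which this happens have expected total
length at most $128S^2x\omega(u)/R$.

Now suppose that $e$ witnesses the weakness of $v$, that $P=P_v$ is in our
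class, and that its protected holes have measure at least $\theta H/2$. At the
end of the opening, the holes of $P$ have measure less than
$H/(4d)\leq\theta H/4$. So a set of protected holes of measure at least
$\theta\gamma\lambda(P)/4$ has been assigned during the opening. Each of these
points is assigned to a leaf below $v$, since $P$ is the page of $v$. By lemma
\ref{unshaded}(1), this leaf is not below a marked child of $v$. Therefore
\emph{the longest common prefix of this leaf and the owner of the point is
exactly $v$}.

It follows that the sets obtained for different nodes $v$ are disjoint. So the
pages in question have total length at most
$$
\frac{4}{\theta\gamma}\cdot8\gamma S\omega(u)=\frac{32S}{\sqrt R}\,x\omega(u).
$$
Altogether, the pages of the nodes whose weakness is witnessed by $e$ have
conditional expected total length
$O\big(S^2\log(1/\eps)R^{-1/2}\big)\,x\omega(u)$. Finally, $x\omega(u)$ is the
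total weight of the nodes at which $e$ is a pass. By lemma \ref{counts}, the
sum of $x\omega(u)$ over all passes is at most $Nd$. We conclude by
(\ref{sizes}).
\end{proof}

\subsection{The pages around a point}

Fix a point $z$. For $j<d$, let $I_j$ be the dyadic interval of length $y_j$
containing $z$. At each moment put
$$
h^*_j(z)=\left\{
\begin{array}{ll}
1 & \mbox{ if $z$ is a hole,}\\
\max_{j\leq i<d}h(I_i) & \mbox{ otherwise.}
\end{array}\right.
$$
This quantity is non-increasing in time. Let $t_g(j)$ be the first moment, if
there is one, at which $h_j^*(z)\leq\tau_g$. It is a moment at which a leaf is
played. The maximum in the definition ensures that deeper intervals go first:
\begin{equation}\label{monotone}
\mbox{if $t_g(j)$ exists and $i\geq j$, then $t_g(i)\leq t_g(j)$.}
\end{equation}

In this subsection we condition on the history up to the moment when $z$ is
assigned, say to the leaf $\pi$. Let $v_j$ be the ancestor of $\pi$ of depth
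$j$. We consider only blocks and passes rooted at ancestors of $\pi$, and only
windows of these blocks whose coin has not yet been tossed. If such a window
$W$ gets heads, we write $e(W)$ for the pass that it launches at an ancestor of
$\pi$. A family \emph{ends} when its last window has been treated. Put
$$
\Delta=2LNd/\sqrt R .
$$

\begin{lemma}\label{selection}
Fix $g$. Suppose that just before the coin of each window $W$ is tossed, a set
$C(W)\subseteq W$ is chosen as a function of the history, consisting of depths
$j$ for which $t_g(j)$ has not yet occurred.

Let $X$ be the number of depths $j$ such that, for some $W$ which gets heads,
$j\in C(W)$ and $t_g(j)$ occurs during $e(W)$. Let $Y$ be the number of depths
$j$ such that, for some $W$ which gets tails, $j\in C(W)$ and $t_g(j)$ occurs
before the family of $W$ ends. Then
$$
\E X\leq\tfrac18\,\E Y+\Delta .
$$
\end{lemma}

\begin{proof}
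suppose that $W\ni j$ gets tails. Until its family ends, the windows treated by
its block consist of depths less than $j$, and the jobs they hand over are
located deeper than $j$. So no coin of a window containing $j$ is tossed in
this period. Consequently each $j$ counted by $Y$ is counted because of exactly
one window.

Consider a family $W_1,\ldots,W_R$, listed in order of treatment, so that $W_1$
is the deepest. Let $w$ be the common length of these windows, and let $X'$ and
$Y'$ be the contributions of the family to $X$ and $Y$. Put $\xi_i=|C(W_i)|$ if
$W_i$ gets heads and $\xi_i=-|C(W_i)|/8$ if it gets tails, with $\xi_i=0$ for
coins tossed before $z$ was assigned. The $\xi_i$ are martingale differences
bounded by $w$.

Let $W_q$ be the last window of the family which contributes to $X'$, with
$q=0$ if there is none. By (\ref{monotone}), when $e(W_q)$ is over, $t_g(j)$
has occurred for every $j\in W_1\cup\ldots\cup W_{q-1}$. Thus each window $W_i$
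with $i<q$ which gets tails contributes $|C(W_i)|$ to $Y'$. Hence
$$
X'-Y'/8\leq\xi_1+\ldots+\xi_q\leq\max_{0\leq k\leq R}(\xi_1+\ldots+\xi_k).
$$
By Doob's $L^2$ inequality, the right-hand side has conditional expectation at
most $2\sqrt R\,w=2(Rw)/\sqrt R$, given the history before the first of these
coins that remains to be tossed.

A depth $j$ is covered by at most $L$ families for each pass at $v_j$. So the
lengths $Rw$ of all the families add up to at most $LNd$. Summing over the
families gives the result.
\end{proof}

For $g\geq2$, call $t_g(j)$ \defin{paid} if it occurs during $e(W)$ for some
window $W\ni j$ whose coin is tossed after $t_{g-1}(j)$. Call a pass of
negative order \defin{late} if it is, or descends from, a pass of order $-1$
whose coin is tossed after $z$ is assigned. We say that the depth $j$ is
\defin{lucky} for $z$ if at least one of the following holds:
\begin{itemize}
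\item[(a)] some $t_g(j)$ occurs during a late pass of order $-T$ at $v_j$;
\item[(b)] $t_G(j)$ exists, and at most $T+1$ of the moments
$t_2(j),\ldots,t_G(j)$ are unpaid.
\end{itemize}

\begin{proposition}\label{lucky}
For large $T$, the expected number of lucky depths is at most $4^{-T}d$.
\end{proposition}

\begin{proof}
fix $g$. For $1\leq r\leq T$, let $X_r$ be the number of depths $j$ such that
$t_g(j)$ occurs during a late pass of order $-r$ at $v_j$. For $r<T$ apply
lemma \ref{selection} as follows. If $W$ is a window of a late pass of order
$-r$, let $C(W)$ consist of all $j\in W$ for which $t_g(j)$ has not yet
occurred. Otherwise let $C(W)$ be empty. Then $X=X_{r+1}$ and $Y\leq X_r$, so
$\E X_{r+1}\leq\E X_r/8+\Delta$. As $X_1\leq d$, the expected number of depths
satisfying (a) is at most
$$
G\,(8^{1-T}d+2\Delta).
$$

Next, let $a_{g,k}$ be the expected number of depths $j$ such that $t_g(j)$
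exists and exactly $k$ of $t_2(j),\ldots,t_g(j)$ are unpaid. Put $a_{g,-1}=0$.
Apply lemma \ref{selection} to the index $g+1$. Let $C(W)$ consist of those
$j\in W$ for which $t_g(j)$ has occurred, with exactly $k$ unpaid moments so
far, and $t_{g+1}(j)$ has not. Then $\E Y\leq a_{g,k}$, and $X$ counts every
depth counted by $a_{g,k}$ for which $t_{g+1}(j)$ is paid. Hence
$$
a_{g+1,k}\leq\tfrac18a_{g,k}+\Delta+a_{g,k-1}.
$$
So $b_g=\sum_k8^{-k}a_{g,k}$ satisfies $b_1\leq d$ and
$b_{g+1}\leq b_g/4+2\Delta$. It follows that $b_G\leq4^{1-G}d+3\Delta$. The
expected number of depths satisfying (b) is therefore at most
$$
8^{T+1}b_G\leq32\cdot8^{-T}d+3\cdot8^{T+1}\Delta .
$$
By (\ref{sizes}), the sum of the two bounds is $O(T8^{-T}d)$.
\end{proof}

\subsection{Sealed pages}

Let $v$ be a node of depth $j$ with page $P$. A point $z\in P$ is
\defin{regular} if it is not assigned during a pass of negative order at $v$,
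and if
$$
h_j^*(z)\leq R\,h(P)
$$
holds at the start of every pass at $v$ and at the end of the schedule.

At any given moment, the points of $P$ violating this inequality form a
disjoint union of some dyadic intervals $I$ with $h(I)>Rh(P)$ and, if
$Rh(P)<1$, of some further holes. So they have measure at most $\lambda(P)/R$.
If $v$ is not shaded, lemmas \ref{counts} and \ref{unshaded}(3) now show that
the proportion of irregular points in $P$ is at most
\begin{equation}\label{irregular}
2SNR^{-1/4}+(N+1)/R=o(1).
\end{equation}

\begin{lemma}\label{sealed}
Let $v$ be a sealed node of depth $j$ which is neither shaded nor weak. Then
every regular point $z$ of its page is assigned, and $j$ is lucky for $z$.
\end{lemma}

\begin{proof}
write $P$ for the page and $t_g$ for $t_g(j)$. At the end of the schedule
$h_j^*(z)\leq R\eps=\tau_G$. So $z$ is assigned, necessarily to a leaf below
$v$. Thus $v=v_j$, and $t_1\leq\ldots\leq t_G$ all exist. At each $t_g$ some
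point of $P$ is assigned, so the leaf played at that moment is below $v$.

Call a pass at $v$ \emph{mature} if $h(P)\leq3/4$ at its start. From $t_1$
onwards, $h(P)\leq1/2$. By lemma \ref{unshaded}(3), a pass of order $0$ at $v$
assigns within $P$ a set of measure at most $S2^{1-T}M^{-j}\leq\lambda(P)/4$.
Hence all passes at $v$ which start after $t_1$ are mature, and so are all
passes at $v$ of order $\leq0$ during which some $t_g$ occurs.

We claim that \emph{the opening of a mature pass contains $t_g$ for at most one
index $g$}. Otherwise it contains $t_g$ and $t_{g+1}$ for some $g$. At the
start of the pass $h_j^*(z)>\tau_g$, so $h(P)>\tau_g/R\geq\eps$ by regularity.
Since $v$ is not weak, at the end of the opening we have
$$
h_j^*(z)\geq h(P)>\frac{\tau_g}{4dR}>\tau_{g+1},
$$
a contradiction.

Note also that no leaf below $v$ is played between the toss of a coin and the
start of the pass at $v$ which it launches.

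Suppose that some $t_g$ occurs during a pass of order $-T$ at $v$, and consider
the pass of order $-1$ from which it descends. The point $z$ is assigned no
later than $t_g$ and, being regular, not during that pass. So it is assigned
before the corresponding coin is tossed, and (a) holds.

Suppose now that no $t_g$ occurs during a pass of order $-T$ at $v$. Let
$g\geq2$, and assume that $t_g$ occurs during a pass of negative order at $v$.
Let $e$ be the one of least order. By lemma \ref{unshaded}(2), $t_g$ lies in
the opening of $e$. By the claim, $t_{g-1}$ precedes $e$, hence also the toss
of its coin. So $t_g$ is paid.

An unpaid moment thus lies outside all passes of negative order at $v$. By
lemma \ref{unshaded}(2), it lies in the opening of every pass at $v$ during
which it occurs. Let $e_0$ be the pass of order $0$ at $v$ during which $t_1$
occurs. Every later leaf below $v$ is played during $e_0$, or during a second
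subpass which starts after $e_0$ and is launched by one of the $T$ passes from
which $e_0$ descends. These are at most $T+1$ passes, all mature. By the claim
each contains at most one unpaid moment, so (b) holds.
\end{proof}

\medskip
\begin{proof}(of theorem \ref{theorem_filling})
the pages of shaded nodes have expected total length $o(d)$ by lemma
\ref{counts}, and so do the pages of weak nodes by lemma \ref{weak}. By
(\ref{irregular}), the irregular parts of the remaining pages have total
measure $o(d)$. By lemma \ref{sealed}, what is left of the sealed pages has
total measure at most
$$
\int_{z\ \mathrm{assigned}}\#\{j:j\mbox{ is lucky for }z\}\,d\lambda(z).
$$
The assigned set has measure at most $S$. By Fubini's theorem and proposition
\ref{lucky}, the expectation of this integral is at most $S4^{-T}d=o(d)$.
\end{proof}

\section{Monotone complexity}\label{gap}

\subsection{Adding a layer}

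From now on we read each node of section \ref{schedule} as a binary word, by
concatenating its letters.

\begin{proposition}\label{layer}
For every sufficiently large $T$ there is an integer $D=dm+O(\log(1/\eps))$
with the following property. If depth $n$ forces $f$ and $1\leq f\leq2^{T-4}$,
then depth $n+D$ forces $f+\eps/8$.
\end{proposition}

\begin{proof}
we first obtain an additive gain, and then use up the whole budget.

\textbf{An additive gain.}
We show that in every game $\G(n+dm,A)$ the Client can keep the cost at most
$1$ and end either with a stuck Server or with
\begin{equation}\label{gain}
\mathrm{area}\geq f\cdot\mathrm{cost}+\eps/4 .
\end{equation}
If not, the Server has a deterministic strategy which prevents this. Let the
Client play against it as follows.

The Client runs the random schedule. To play a leaf, it runs a strategy forcing
$f$ below that leaf and at scale $M^{-d}$. The answers to these requests cover
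a set of measure at least $fM^{-d}$. Assign to the leaf the leftmost part of
this set of measure exactly $fM^{-d}$. Different leaves are incomparable, so
their sets are disjoint. When the schedule is over, the Client requests
$(v,y_{|v|})$ for every node $v$ of depth less than $d$ below which at least
half of the leaves have been played. Let $P_v$ be the answer. By the rules of
the game, $P_v$ meets only sets assigned to leaves below $v$.

Let $w\leq1$ be the total weight of the played leaves. The request at $v$ is at
most the weight of the played leaves below $v$, and the strategy run below a
leaf costs at most the weight of that leaf. So the cost never exceeds $w$. In
particular the Server is never stuck, and we have defined a filling of rate
$f$.

By lemma \ref{counts} and Markov's inequality, each node of depth less than $d$
receives a page with probability at least $1-2/R$. So the pages have expected
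total length at least $3d/8$. By theorem \ref{theorem_filling}, the pages of
nodes which are not sealed have expected total length at least $d/4$. Let $H_j$
be the measure of the final holes in the pages of depth $j$; these pages are
disjoint. Then $\E\sum_{j<d}H_j\geq\eps d/4$. The assigned set has measure
$fw$, so
$$
\mathrm{area}\geq fw+\max_{j<d}H_j\geq f\cdot\mathrm{cost}+\frac1d\sum_{j<d}H_j .
$$
Hence some outcome of the schedule satisfies (\ref{gain}), a contradiction.

\textbf{Using the whole budget.}
Let $\delta$ be the largest power of two not exceeding $\eps2^{-T}$. Let $q$ be
the least integer with $2^q\geq2^T/(\eps\delta)$, and put $D=dm+q$. The Client
plays the strategy just obtained at scale $\delta$, successively below the
$2^q$ words of length $q$. It stops as soon as a completed copy leaves the
total cost above $1-\delta$. Costs and areas of different copies add up, so the
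cost stays at most $1$. Each copy contributes to the area at least $f$ times
its cost, plus $\delta\eps/4$.

If all $2^q$ copies are played, the area is at least $2^{T-2}\geq f+1$.
Otherwise the cost exceeds $1-\delta$, so at least $(1-\delta)/\delta$ copies
have been played. The area is then at least
$(1-\delta)(f+\eps/4)\geq f+\eps/8$.
\end{proof}

\subsection{The gap on the Cantor space}

\begin{theorem}\label{theorem_gap}
There is a constant $c>0$ such that, for every sufficiently large $n$, some
binary word $x$ with $|x|\leq n$ satisfies
$$
\Km(x)-\KA(x)\geq c\,\frac{(\log n)^{1/5}}{(\log\log n)^{2/5}} .
$$
\end{theorem}

\begin{proof}
let $T$ be large. Start from the fact that depth $0$ forces $1$, and apply
proposition \ref{layer} at most $2^T/\eps$ times. We obtain a depth which
forces a number greater than $A=2^{T-4}$. The area cannot exceed $A$ in a game
played inside $[0,A)$. So there is a least $n_T$ such that, in $\G(n_T,A)$, the
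Client can make the Server stuck at cost at most $1$. By (\ref{sizes}),
$$
\log n_T=O(T^5\log^2T).
$$
The games are finite, so $n_T$ and such a strategy can be computed from $T$ by
exhaustive search.

Run this strategy against the optimal monotone machine. To answer a request
$(x,2^{-a})$, wait for a word $p$ of length $a+T-4$ which produces $x$, and
take the interval $A\cdot[0.p,\,0.p+2^{-|p|})$. It is dyadic and has length
$2^{-a}$. Such answers are legal, since comparable inputs produce only
comparable words. Hence some request $(x_T,2^{-a})$ is never answered, which
means that
$$
\Km(x_T)>a+T-4 .
$$

Let $\mu_T(x)$ be the final cost of the requests made in this play at
extensions of $x$, including $x$ itself. This is a semimeasure, lower
semi-computable uniformly in $T$, and $\mu_T(x_T)\geq2^{-a}$. So
$\sum_T\mu_T/T^2$, taken over all large $T$, is a lower semi-computable
semimeasure. It follows that $\KA(x_T)\leq a+2\log T+O(1)$, and therefore
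$$
\Km(x_T)-\KA(x_T)\geq T-2\log T-O(1),\qquad|x_T|\leq n_T .
$$
Given $n$, take $T=\lfloor c_0(\log n)^{1/5}(\log\log n)^{-2/5}\rfloor$, with
$c_0>0$ small enough that $n_T\leq n$.
\end{proof}

Since the bound is eventually increasing in $n$ and tends to infinity, we get:

\begin{corollary}
For every $\alpha<1/5$ there are infinitely many binary words $x$ with
$\Km(x)-\KA(x)\geq(\log|x|)^\alpha$.
\end{corollary}

\subsection{The gap on a computable metric space}

Let $(X,\rho)$ be a non-empty computable metric space in the sense of
\cite{HR09}: it is complete, and has a dense sequence of \emph{ideal points}
whose mutual distances are uniformly computable. An \emph{ideal ball} $B(s,r)$
has an ideal center and a positive rational radius. We say that $B(s,r)$ is
\emph{formally included} in $B(s',r')$ if $(s,r)=(s',r')$ or
$\rho(s,s')+r<r'$. This relation is r.e.

Suppose that $X$ has no isolated point. Then we can compute ideal balls
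$(B_x)_{x\in2^*}$ such that $B_{x0}$ and $B_{x1}$ are disjoint and formally
included in $B_x$: find two distinct ideal points in $B_x$ and take small
radii. In a Euclidean space, $B_x$ can be given radius $2^{-O(|x|)}$.

\begin{definition}
A \defin{machine over $X$} is a r.e.\ set $V$ of pairs $(p,B)$, where $p$ is a
word and $B$ an ideal ball, such that balls paired with comparable words
intersect. A word \defin{confines} $V$ to $B$ if one of its prefixes is paired
with a ball formally included in $B$. Let $\ell_V(B)$ be the least length of
such a word, and let $\Pr_V(B)$ be the probability that a uniformly random
sequence begins with one.
\end{definition}

\begin{corollary}\label{corollary_metric}
Suppose that $X$ has no isolated point. There are a machine $V$ over $X$ and a
constant $c>0$ with the following property. For every machine $V'$ over $X$ and
every sufficiently large $n$, some $x$ with $|x|\leq n$ satisfies
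$\Pr_V(B_x)>0$ and
$$
\ell_{V'}(B_x)\geq-\log\Pr\nolimits_V(B_x)+
c\,\frac{(\log n)^{1/5}}{(\log\log n)^{2/5}} .
$$
\end{corollary}

\begin{proof}
take a monotone machine which produces each $x$ with probability at least
$\mathbf{a}(x)$. Let $V$ pair $p$ with $B_x$ whenever $p$ produces $x$. Then
$V$ is a machine over $X$, and $\Pr_V(B_x)\geq\mathbf{a}(x)>0$.

The balls $B_x$ and $B_y$ are disjoint when $x$ and $y$ are incomparable. So
the pairs $(p,x)$ such that $p$ confines $V'$ to $B_x$ form a monotone machine.
Hence $\Km(x)\leq\ell_{V'}(B_x)+O(1)$, and theorem \ref{theorem_gap} applies.
\end{proof}

\begin{thebibliography}{9}

\bibitem{Day11}
A.~R. Day, Increasing the gap between descriptional complexity and algorithmic
probability, Trans. Amer. Math. Soc. 363 (2011) 5577--5604.

\bibitem{Gac83}
P.~G\'acs, On the relation between descriptional complexity and algorithmic
probability, Theoret. Comput. Sci. 22 (1983) 71--93.

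\bibitem{Gac05}
P.~G\'acs, Uniform test of algorithmic randomness over a general space,
Theoret. Comput. Sci. 341 (2005) 91--137.

\bibitem{HR09}
M.~Hoyrup, C.~Rojas, Computability of probability measures and Martin-L\"of
randomness over metric spaces, Inform. and Comput. 207 (2009) 830--847.

\bibitem{Lev73}
L.~A. Levin, On the notion of a random sequence, Soviet Math. Dokl. 14 (1973)
1413--1416.

\bibitem{Sch73}
C.~P. Schnorr, Process complexity and effective random tests, J. Comput. System
Sci. 7 (1973) 376--388.

\bibitem{SUV17}
A.~Shen, V.~A. Uspensky, N.~Vereshchagin, Kolmogorov Complexity and Algorithmic
Randomness, Mathematical Surveys and Monographs 220, American Mathematical
Society, 2017.

\bibitem{ZL70}
A.~K. Zvonkin, L.~A. Levin, The complexity of finite objects and the
development of the concepts of information and randomness by means of the
theory of algorithms, Russian Math. Surveys 25~(6) (1970) 83--124.

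\end{thebibliography}

\end{document}
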